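# Ruling out the alternating group for random polynomials and random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a non-degenerate probability law on $\mathbb Z$. We consider polynomials with independent coefficients, characteristic polynomials of tridiagonal matrices with independent diagonal entries, and characteristic polynomials of matrices with independent entries. In each model we prove unconditionally that, with probability $1-O(n^{-\delta})$, some prime divides the discriminant exactly once. The Galois group therefore contains a transposition and is not contained in $A_n$. Together with known transitivity results, or with a zero-free half-plane for Dedekind zeta functions, this shows that the group is $S_n$. The main new step treats repeated factors modulo $p$ as tangencies between two independent random curves.

## 1. Introduction

Let $\mu$ be a probability measure on $\mathbb Z$ that is not a point mass. We study three random polynomials $P\in\mathbb Z[x]$ of large degree $n$.

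* **Model I.** $P=\sum_{j=0}^n\omega_jx^j$, where $\omega_1,\dots,\omega_{n-1}$ are independent with law $\mu$, and $\omega_0,\omega_n$ are fixed nonzero integers of absolute value at most $n$. After conditioning on the extreme coefficients, this includes random $0/1$ polynomials and random $\pm1$ polynomials.
* **Model II.** $P=\det(x-H)$, where $H$ is tridiagonal, its diagonal entries $V_1,\dots,V_n$ are independent with law $\mu$, and the entries adjacent to the diagonal equal $1$.
* **Model III.** $P=\det(x-M)$, where all $n^2$ entries of $M$ are independent with law $\mu$.

In each model the Galois group $\operatorname{Gal}(P)$ is expected to be $S_n$ with probability tending to one.

### Previous results

Under the extended Riemann hypothesis, $\operatorname{Gal}(P)\in\{A_n,S_n\}$ with high probability. For finitely supported $\mu$, this is due to Breuillard and Varjú [BV] in Model I and to Eberhard [Eb] in Model III. In Model II it is due to Bary-Soroker, Garzoni and Sodin [BGS], under the tail condition
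$$\mu\{u:|u|\ge k\}\le B(\log k)^{-b}\quad(k\ge3),\qquad\text{for some }B,b>0.\tag{T}$$
Unconditional versions for special measures appear in [BK, BKK, Eb]. Kogler [Kog] recently proved irreducibility of random $0/1$ polynomials unconditionally.

Recent preprints of Cureton–Thorner [CT], with $\sigma=31/32$, and Liu [Liu], which build on work of OpenAI, give the following substitute for the Riemann hypothesis.

**(Z)** *There is $\sigma<1$ such that no Dedekind zeta function vanishes in $\operatorname{Re}s>\sigma$.*

None of these results distinguishes $A_n$ from $S_n$. For Model II this is posed as an open problem in [BGS]. In Model I, Bary-Soroker and Goldgraber [BG] obtained $S_n$ when the range of the coefficients grows with $n$.

The best result for a fixed measure is due to Blachar, Breuillard and Kozma [BBK]. They treat monic polynomials in Model I, with $\mu$ finitely supported and $-\log\|\mu\|_2^2>12$, and show that the discriminant is a square with probability $O(1/\log n)$. Their hypothesis requires more than $160{,}000$ possible coefficient values. I know of no previous result excluding $A_n$ for a fixed measure in Model II or III.

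### New results

**Theorem A.** *There is an absolute constant $\delta>0$ with the following property. Let $\mu$ be any probability measure on $\mathbb Z$ that is not a point mass. In each of Models I, II and III, with probability $1-O_\mu(n^{-\delta})$, some prime divides $\operatorname{disc}P$ exactly once and $\operatorname{Gal}(P)$ contains a transposition.*

Theorem A needs no entropy assumption, no tail assumption and no information about zeta functions.

**Theorem B.** *Assume (Z), and let $\mu$ also satisfy (T). In each of Models I, II and III,*
$$\mathbb P\big(P\text{ is irreducible and }\operatorname{Gal}(P)=S_n\big)=1-O(n^{-\delta}).$$

Since the extended Riemann hypothesis implies (Z), this answers the question of [BGS] with probability tending to one. Given [CT] or [Liu], Theorem B is unconditional. It covers $\pm1$ polynomials, the Bernoulli–Anderson model and $\pm1$ matrices. The following cases do not need (Z).

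**Corollary C.** *With probability tending to one, $\operatorname{Gal}(P)=S_n$ for:*

1. *a uniformly random $0/1$ polynomial with $\omega_0=\omega_n=1$;*
2. *a monic polynomial whose other coefficients are uniform on a fixed interval of at least $35$ integers, conditioned on $\omega_0\ne0$;*
3. *Model III, when $\mu$ is finitely supported and uniform modulo a product of four distinct primes.*

*Proof.* By Theorem A it suffices that $\operatorname{Gal}(P)\supseteq A_n$ with high probability. This is proved in [BKK] for (2) and in [Eb] for (3). In (1), $P$ is irreducible with high probability by [Kog]. Also, $P$ modulo $2$ is uniform among monic polynomials with constant term $1$. By [BKK, Proposition 2.4], the probability that $P$ is irreducible while $\operatorname{Gal}(P)\not\supseteq A_n$ therefore tends to zero. ∎

I have not optimized $\delta$. The method does not give the exponentially small failure probability that one might expect in Models II and III, and it does not treat full symmetric matrices.

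### The method

We look for a prime $p$ modulo which $P$ has exactly one multiple root. A double root in $\mathbb F_p$ occurs with probability about $1/p$, and $\sum1/p$ diverges. This plan is described in [BBK], where it is noted that excluding all other repeated factors "seems beyond current techniques". There are too many possible factors of high degree for a union bound.

We instead split the randomness into two independent halves. The equation $P=0$ becomes $F=G$, for independent random rational functions $F$ and $G$, and a multiple root becomes a tangency of their graphs. If tangency were likely, $m$ samples of each function would give about $m^2$ tangencies. The polynomial method of Ellenberg, Solymosi and Zahl [ESZ] allows only $O((nm)^{3/2})$. This handles all high degrees at once.

### Conventions

Constants $c,C>0$ and implied constants may depend on $\mu$, and $n$ is large. Write $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. Fix two atoms of $\mu$, with difference $v\neq0$. If $\omega$ has law $\mu$, then
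$$|\mathbb E\,e(\omega t)|\le\exp(-c\|vt\|^2).\tag{1}$$
Suppose $p\nmid v$, and let $g_j$ be vectors spanning an $\mathbb F_p$-space of dimension at least $r$. For independent $\omega_j$ with law $\mu$,
$$\max_y\mathbb P\Big(\sum\omega_jg_j=y\Big)\le(1-c)^r.\tag{2}$$
To see this, condition on all coefficients except those of $r$ independent vectors.

The constant $\delta\le1/100$ is chosen in Section 5. Put
$$d_0=\lceil n^{3\delta}\rceil,\qquad \varepsilon=\exp(-n^{7\delta}).$$
A *test prime* is a prime $p$ with $\exp(n^\delta)<p\le\exp(n^{2\delta})$. By Mertens' theorem, the reciprocals of the test primes sum to $\delta\log n+O(1)$.

Call $\alpha\in\overline{\mathbb F}_p$ *low* if its degree over $\mathbb F_p$ is at most $d_0$, and *high* otherwise. For every test prime and large $n$ we have $(1-c)^{d_0/4}\le p^{-8}$.

## 2. Repeated factors as tangencies

Let $\mathcal D\subseteq\overline{\mathbb F}_p$. Two distinct rational functions *touch* if, at some point of $\mathcal D$, both are finite and their difference has a multiple zero. The next lemma follows the argument of [ESZ], with the dependence on the degree made explicit.

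**Lemma 2.1.** *Consider $m$ distinct functions in $\overline{\mathbb F}_p(x)$ of degree at most $n$, where $p>6nm$. Suppose no three take the same value at a point of $\mathcal D$. Then at most $18(nm)^{3/2}$ pairs touch.*

*Proof.* Let $D=\lceil5\sqrt{nm}\rceil\le 6\sqrt{nm}$. We show that every nonempty subfamily has a member touching at most $3nD$ of its other members. Removing such members one at a time then proves the lemma.

Suppose a subfamily $\mathcal F$ has no such member. If $\Psi(x,y,z)$ has total degree at most $D$, and $f\in\mathcal F$ has denominator $h$, then
$$h^{2D}\,\Psi(x,f,f')$$
is a polynomial of degree at most $3nD$. Since $\binom{D+3}{3}>m(3nD+1)$, some nonzero $\Psi$ satisfies $\Psi(x,f,f')=0$ for all $f\in\mathcal F$. Choose one of least degree.

Suppose $f,g\in\mathcal F$ touch at $\alpha$, and put $t=x-\alpha$. Then $g-f=\gamma t^k+O(t^{k+1})$, with $\gamma\ne0$ and $2\le k\le2n<p$. Since $2(k-1)\ge k$,
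$$0=\Psi(x,g,g')-\Psi(x,f,f')=k\gamma\,\Psi_z\big(\alpha,f(\alpha),f'(\alpha)\big)\,t^{k-1}+O(t^k).$$
Hence $\Psi_z(x,f,f')$ vanishes at $\alpha$.

Different functions touch $f$ at different points, because no three agree at a point of $\mathcal D$. So $\Psi_z(x,f,f')$ has more than $3nD$ zeros and vanishes identically, for every $f\in\mathcal F$. By minimality, $\Psi_z=0$.

As $D<p$, it follows that $\Psi$ does not involve $z$. Viewed as a polynomial in $y$ over $\overline{\mathbb F}_p(x)$, it has degree at most $D$ and at least $|\mathcal F|>D$ roots. This is a contradiction. ∎

**Lemma 2.2.** *Let $p$ be a test prime, and let $F,G\in\mathbb F_p(x)$ be independent random functions of degree at most $n$. Suppose*
$$\mathbb P(F(\alpha)=y)\le2/p,\qquad\mathbb P(G(\alpha)=y)\le2/p$$
*for all $\alpha\in\mathcal D$ and $y\in\overline{\mathbb F}_p\cup\{\infty\}$, where $\mathcal D\ne\emptyset$. Then the probability that $F$ and $G$ coincide, touch, or share a pole in $\mathcal D$ is $O(n^{3/2}p^{-1/8})$.*

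*Proof.* Conditioning on $F$ shows that coincidence and a shared pole have probability $O(n/p)$.

Take $m=\lfloor p^{1/4}\rfloor$ independent copies of each of $F$ and $G$. Two given copies coincide with probability at most $2/p$. Two distinct functions agree at no more than $2n$ points, so a third copy agrees with both somewhere in $\mathcal D$ with probability at most $4n/p$.

Thus Lemma 2.1 applies to the $2m$ copies, except with probability $O(m^3n/p)$. Counting touching pairs $(F_i,G_j)$ in expectation gives
$$m^2\,\mathbb P(F,G\text{ touch})\le18(2nm)^{3/2}+m^2\cdot O(m^3n/p).$$
Divide by $m^2$. ∎

We need this estimate conditionally on the rare event
$$D_{p,a}=\{a\text{ is a multiple root of }P\bmod p\}.$$

**Proposition 2.3.** *Let $p$ be a test prime and $a\in\mathbb F_p$. Suppose*
$$P\equiv A_1B_2-A_2B_1\pmod p,$$
*where $A=(A_1,A_2)$ and $B=(B_1,B_2)$ are independent pairs of coprime polynomials over $\mathbb F_p$, of degrees at most $n$, with $A_2,B_2\neq0$. Suppose that for every $\alpha\in\mathcal D$, every $y$, and every pair $\tau$ of residues modulo $(x-a)^2$,*
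$$\mathbb P\big(A\equiv\tau,\ (A_1/A_2)(\alpha)=y\big)\le p^{-1}\,\mathbb P(A\equiv\tau)+p^{-8},\tag{3}$$
*and that the same holds for $B$. Then*
$$\mathbb P\big(D_{p,a},\ P\bmod p\text{ has a multiple root in }\mathcal D\big)\le Cn^{3/2}p^{-1/8}\,\mathbb P(D_{p,a})+2p^{-3}.$$

*Proof.* Condition on $A$ and $B$ modulo $(x-a)^2$. This decides $D_{p,a}$ and leaves $A$ and $B$ independent. Each pair has at most $p^4$ possible residues, so discarding the residues of probability below $p^{-7}$ costs at most $2p^{-3}$.

For the remaining residues, (3) shows that $F=A_1/A_2$ and $G=B_1/B_2$ satisfy the hypothesis of Lemma 2.2. By coprimality, a multiple root of $P$ is either a common pole of $F$ and $G$, or a multiple zero of $F-G=P/(A_2B_2)$ at which both are finite. ∎

## 3. A criterion for a transposition

For $0\le a<p$, write $P(a+t)=c_0+c_1t+c_2t^2+\cdots$, and define
$$E_{p,a}=\{p\mid c_0,\ \ p^2\nmid c_0,\ \ p\mid c_1,\ \ p\nmid c_2\}\subseteq D_{p,a}.$$
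This event depends only on the image of $P$ in the local ring
$$R_{p,a}=\mathbb Z[x]/(p^2,(x-a)^3).$$

**Proposition 3.1.** *Let $\mathcal P$ be a set of test primes, none dividing the leading coefficient of $P$, with $\sum_{p\in\mathcal P}1/p=\delta\log n+O(1)$. For $p\in\mathcal P$, let $\mathcal A_p\subseteq\{0,\dots,p-1\}$ omit at most $n$ residues. Consider the pairs $(p,a)$ with $p\in\mathcal P$ and $a\in\mathcal A_p$. Assume:*

**(H1)** *There are numbers $\theta_p=p^{-2}+O(p^{-3})$ such that, for any $j\le\log^2n$ distinct pairs,*
$$\mathbb P\Big(\bigcap_{i\le j}E_{p_i,a_i}\Big)=\prod_{i\le j}\theta_{p_i}+O(\varepsilon).$$

**(H2)** *For every pair,*
$$\mathbb P(D_{p,a},\ P\bmod p\text{ has a multiple root other than }a)=O(p^{-2}n^{-2\delta}).$$

*Then the conclusion of Theorem A holds for $P$.*

*Proof.* The sum $S$ of $\theta_p$ over all pairs is $\delta\log n+O(1)$. Let $k$ be the largest even integer not exceeding $\log^2n$. Apply the Bonferroni inequalities of order $k$, and compare with independent events of probabilities $\theta_p$. This gives
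$$\mathbb P(\text{no }E_{p,a}\text{ occurs})\le e^{-S}+\frac{S^{k+1}}{(k+1)!}+O\big(\varepsilon\,e^{3kn^{2\delta}}\big)=O(n^{-\delta}).$$
The events in (H2) have total probability $O(n^{-2\delta}\log n)$. So, with probability $1-O(n^{-\delta})$, some $E_{p,a}$ occurs and $a$ is the only multiple root modulo $p$.

In that case Hensel's lemma gives $P=fg$ over $\mathbb Z_p$. Here $f(a+t)$ is an Eisenstein quadratic, and $g\bmod p$ is separable of degree $n-2$ and prime to $f\bmod p$. Since $p$ is odd,
$$\operatorname{disc}P=\operatorname{disc}f\cdot\operatorname{disc}g\cdot\operatorname{Res}(f,g)^2$$
has $p$-adic valuation one. The inertia group at $p$ exchanges the roots of $f$ and fixes those of $g$. ∎

A *test ring* is a quotient of $\mathbb Z[x]$ of one of the following two kinds, formed using test primes:

* a product of at most $\log^2n$ rings $R_{p,a}$, for distinct pairs $(p,a)$;
* a ring $\mathbb F_p[x]/(f)$, with $f$ monic of degree at most $2d_0+2$.

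There are at most $\exp(n^{6\delta})$ test rings, each of size at most $\exp(n^{6\delta})$. Call a random element of a finite set *nearly uniform* if its law is within total variation distance $\varepsilon$ of the uniform law.

If $P$ is nearly uniform in the relevant rings of the first kind, then (H1) holds with $\theta_p=p^{-2}(1-1/p)^2$, and $\mathbb P(D_{p,a})=O(p^{-2})$.

Next, let $g\ne x-a$ range over any set of monic irreducible polynomials of degree at most $d_0$. If $P$ is nearly uniform modulo each $(p,(x-a)^2g^2)$, then
$$\sum_g\mathbb P\big((x-a)^2g^2\mid P\bmod p\big)\le\sum_{d=1}^{d_0}p^d\,(p^{-2-2d}+\varepsilon)=O(p^{-3}).\tag{4}$$

## 4. Model I: independent coefficients

Put $m_0=n^{13\delta}$. The next lemma adapts an argument of Konyagin [Kon], also used in [BV, BBK], to general finite rings.

**Lemma 4.1.** *Let $R=R_1\times R_2$ be a test ring in which $x$ is a unit, where $R_2$ may be trivial. Suppose $x$ has multiplicative order greater than $m_0$ in every residue field of $R_1$. If an additive homomorphism $\chi:R\to\mathbb R/\mathbb Z$ is nonzero on $R_1$, then*
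$$|\mathbb E\,e(\chi(P))|\le e^{-\sqrt n}.$$

*Proof.* Put $d=\lfloor2n^{6\delta}\rfloor$, $T=\lceil\log^4n\rceil$ and $\ell=2Td$. Then $2^{d-1}>|R|$. Let $t_j\in(-\frac12,\frac12]$ represent $v\chi(x^j)$.

By (1), it suffices to show that $\sum t_j^2\ge1/(10\log n)$ on every interval of $3\ell$ consecutive indices. Suppose this fails. Since $x$ is a unit, we may replace $\chi$ by a shift and assume that the interval is $0\le j<3\ell$.

Fix $1\le q\le2T$. By Hoeffding's inequality, all but a fraction $4\ell/n<\frac12$ of the vectors $s\in\{\pm1\}^d$ satisfy
$$\Big|\sum_{i<d}s_it_{j+qi}\Big|<\tfrac12\qquad(0\le j<2\ell).$$
Two such vectors $s,s'$ give the same element $\sum s_ix^{qi}$ of $R$. Then $\sum(s_i-s_i')t_{j+qi}$ is an integer of absolute value less than one, so it is zero.

Let polynomials act on sequences, with $x$ acting as the shift. We have found a nonzero polynomial $A_q$ of degree less than $d$, with coefficients in $\{0,\pm1\}$, such that $F_q=A_q(x^q)$ satisfies $(F_qt)_j=0$ for $0\le j<2\ell$.

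Let $G\in\mathbb Z[x]$ be the monic greatest common divisor of $F_1,\dots,F_{2T}$. We can write $G=\sum B_qF_q$ over $\mathbb Q$ with $\deg B_q<\ell$, by reducing $B_q$ modulo $F_1$ for $q\ge2$. Hence $(Gt)_j=0$ for $0\le j<\ell$.

The powers $1,x,\dots,x^{d-1}$ generate $R$ additively, because the subgroups generated by successive powers at least double in size until they equal $R$. Therefore $\chi$ vanishes on the ideal $GR$.

We claim that every nonzero complex root $\zeta$ of $G$ is a root of unity. At most $\log_2d$ primes $q$ satisfy $\mathbb Q(\zeta^q)\neq\mathbb Q(\zeta)$, since for distinct such primes the fields $\mathbb Q(\zeta^{q_1\cdots q_i})$ strictly decrease. So some prime $q\in(T,2T]$ preserves the field. Mahler measure then satisfies
$$M(\zeta)^q=M(\zeta^q)\le M(A_q)\le\sqrt d.$$
If $\zeta$ is not a root of unity, Dobrowolski's theorem [Dob] gives $\log M(\zeta)\ge(\log n)^{-3}$, and hence $M(\zeta)^q\ge n$. This proves the claim.

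A root of unity of degree less than $d$ has order at most $2d^2\le m_0$. So $G$ is a unit in $R_1$, and $\chi$ vanishes on $R_1$. This is a contradiction. ∎

**Proof of Theorem A in Model I.** Let $\mathcal P$ consist of all test primes. Let $\mathcal A_p$ consist of the nonzero residues of order greater than $m_0$. Lemma 4.1 and Fourier inversion give near uniformity in the rings needed for (H1).

For (H2), fix $a\in\mathcal A_p$ and consider a second multiple root $\alpha$. It is nonzero, because $p\nmid\omega_0$. There are three cases.

*Low $\alpha$ of order greater than $m_0$.* By Lemma 4.1 and (4), these contribute $O(p^{-3})$.

*Low $\alpha$ of order $m\le m_0$.* Apply Lemma 4.1 with $R_1=\mathbb F_p[x]/(x-a)^2$ and $R_2=\mathbb F_p(\alpha)$. It gives
$$\mathbb P(D_{p,a},\ P(\alpha)=0)=p^{-2}\,\mathbb P(P(\alpha)=0)+O(e^{-\sqrt n}).$$
Condition on the $\omega_j$ with $m\nmid j$. What remains of $P(\alpha)$ is a sum of about $n/m$ independent variables with law $\mu$. By (1) and Fourier inversion,
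$$\mathbb P(P(\alpha)=0)=O(\sqrt{m/n}).\tag{5}$$
There are at most $m_0^2$ such $\alpha$. Their total contribution is $O(p^{-2}m_0^{5/2}n^{-1/2})=O(p^{-2}n^{-2\delta})$.

*High $\alpha$.* Take
$$A=\Big(\sum_{j\le n/2}\omega_jx^j,\ 1\Big),\qquad B=\Big(-\sum_{j>n/2}\omega_jx^j,\ 1\Big).$$
Any $d_0$ consecutive powers of $\alpha$ are independent over $\mathbb F_p$. By (2), the left side of (3) is at most $p^{-8}$. Proposition 2.3 bounds the contribution of all high $\alpha$ by $O(n^{3/2}p^{-17/8})$.

Thus (H2) holds, and Proposition 3.1 applies. ∎

## 5. Model II: tridiagonal matrices

After an integer translation of $x$, we may assume that $0$ and $v$ are atoms of $\mu$. Put
$$U(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\quad L(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad T_u=U(x-u)\,w.$$
Let $P_{[i,j]}$ be the characteristic polynomial of the restriction of $H$ to $[i,j]$. By the three-term recurrence, the transfer matrix $\Phi_\ell=T_{V_\ell}\cdots T_{V_1}$ has first column $(P_{[1,\ell]},P_{[1,\ell-1]})$.

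With $m=\lfloor n/2\rfloor$, expansion of the determinant gives $P=A_1B_2-A_2B_1$, where
$$A=(P_{[1,m]},P_{[1,m-1]}),\qquad B=(P_{[m+2,n]},P_{[m+1,n]}).\tag{6}$$
These pairs are independent, and $(B_2,B_1)$ has the law of the first column of $\Phi_{n-m}$. Each pair is coprime modulo every prime, since $\det\Phi_\ell=1$.

We use two elementary facts.

* In a finite ring whose residue characteristics are at least $7$, every $r$ equals $y^2-z^2$ for some units $y,z$. Take $y,z=(s\pm r/s)/2$, where the unit $s$ satisfies $s^2\ne\pm r$ in every residue field.
* Over a local ring, every element of $\mathrm{SL}_2$ is a product of four matrices of the form $U(r)$ or $L(r)$.

Let $q$ be a product of squares of test primes, and set
$$\mathcal S=\mathrm{SL}_2(\mathbb Z/q)\cup\{U(rx):r\in\mathbb Z/q\}\subset\mathrm{SL}_2((\mathbb Z/q)[x]).$$

**Lemma 5.1.** *Let $\pi$ be a unitary representation of $\mathrm{SL}_2((\mathbb Z/q)[x])$, and put $\mathcal T=\mathbb E\,\pi(T_{V_1})$. If $\|\xi\|=1$ and $\|\mathcal T^3\xi\|^2\ge1-\eta^2$, then every element of $\mathcal S$ moves $\mathcal T\xi$ by at most $C\eta$. The constant does not depend on $q$.*

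*Proof.* Put $\xi_i=\mathcal T^i\xi$, and write $\approx$ for equality up to $O(\eta)$. For $i=0,1,2$,
$$\mathbb E\|\pi(T_{V_1})\xi_i-\xi_{i+1}\|^2=\|\xi_i\|^2-\|\xi_{i+1}\|^2\le\eta^2.$$
Hence $\pi(T_0)\xi_i\approx\xi_{i+1}\approx\pi(T_v)\xi_i$. Since $T_0T_v^{-1}=U(v)$ and $T_v^{-1}T_0=L(-v)$, both $\xi_1$ and $\xi_2$ are moved by $O(\eta)$ under $U(v)$ and $L(v)$.

These two matrices generate a Zariski-dense subgroup of $\mathrm{SL}_2(\mathbb Z)$, which surjects onto $\mathrm{SL}_2(\mathbb Z/q)$. By the theorem of Bourgain and Varjú [BoV], the Cayley graphs of the reductions of such a subgroup, over all moduli, form an expander family. So every element of $\mathrm{SL}_2(\mathbb Z/q)$ moves $\xi_1$ and $\xi_2$ by $O(\eta)$.

Now $T_0=U(x)w$ gives $\pi(U(x))\xi_1\approx\xi_2$. Conjugating by $\operatorname{diag}(y,y^{-1})$ gives $\pi(U(y^2x))\xi_1\approx\xi_2$ for every unit $y$. Therefore $\pi(U((y^2-z^2)x))\xi_1\approx\xi_1$ for all units $y,z$. ∎

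**Lemma 5.2.** *Let $q=p^2$, and let $R$ be $R_{p,a}$ or a finite field $\mathbb F_p[x]/(g)$. Let $b_1,\dots,b_k$ be integers such that each $x-b_i$ is a unit in $R$. Then every element of $\mathrm{SL}_2(R)$ is the image of a word in $\mathcal S$ that is congruent to $I$ modulo $\prod(x-b_i)$ and has length at most*
$$C_0(k+1)^4(\log|R|)^{C_0}.$$
*Here $C_0$ is absolute.*

*Proof.* Suppose first that $k=0$. If $R$ is a field, then $\mathcal S$ generates $\mathrm{SL}_2(R)$ by Dickson's theorem [Gor, Theorem 2.8.4]. By Helfgott [Hel] and Dinai [Din], every Cayley graph of $\mathrm{SL}_2$ over a finite field $R$ has diameter $(\log|R|)^{O(1)}$.

If $R=R_{p,a}$, put $t=x-a$. For $r,r'\in\mathbb Z/p^2$, the matrices $U(r+r't)$ and $L(r+r't)$ have bounded length. Modulo $t^3$,
$$[U(rt),L(t)]=\operatorname{diag}(1+rt^2,1-rt^2),$$
and the commutator of this matrix with $U(1)$ is $U(2rt^2)$. So all elementary matrices have bounded length, and hence so do all elements of $\mathrm{SL}_2(R)$.

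For $k=1$, conjugate $U(x-b_1)$ by words representing $\operatorname{diag}(y,y^{-1})$, with $y\in R^\times$. Quotients of two such conjugates represent every $U(r)$, $r\in R$. Conjugating by $w$ gives every $L(r)$. All these words are congruent to $I$ modulo $x-b_1$.

For larger $k$ we use a commutator argument of the kind in [BS]. Since $U(r)=[\operatorname{diag}(2,\frac12),U(r/3)]$, every element of $\mathrm{SL}_2(R)$ is a product of four commutators. If two matrices are congruent to $I$ modulo $f$ and $f'$ respectively, their commutator is congruent to $I$ modulo $ff'$. Thus doubling $k$ multiplies the required length by at most $16$. ∎

We now fix $\delta=\min\{1/100,\ 1/(40C_0)\}$.

**Proposition 5.3.** *Let $n/3\le\ell\le n$.*

*(a) For every test ring $R$ of the first kind, $\Phi_\ell$ is nearly uniform in $\mathrm{SL}_2(R)$.*

*(b) Let $p$ be a test prime, $a\in\mathbb F_p$, and $\alpha\ne a$ low. Up to total variation distance $\varepsilon$, the matrix $\Phi_\ell(\alpha)$ is uniform in $\mathrm{SL}_2(\mathbb F_p(\alpha))$ and independent of $\Phi_\ell$ modulo $(p,(x-a)^2)$.*

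*Proof.* In (a), let $R_1$ be any local factor of $R$. In (b), let $R_1=\mathbb F_p(\alpha)$ and $R=R_1\times\mathbb F_p[x]/(x-a)^2$.

Every element of the direct factor $\mathrm{SL}_2(R_1)$ of $\mathrm{SL}_2(R)$ is the image of a word in $\mathcal S$ of length at most $n^{1/5}$. Indeed, the Chinese remainder theorem lets us choose letters that are trivial at all other primes. We then apply Lemma 5.2, taking for the $b_i$ three copies of each of the other points at the same prime.

Consider a unitary representation of $\mathrm{SL}_2(R)$ with no nonzero $\mathrm{SL}_2(R_1)$-fixed vector. In Lemma 5.1, the average of the $\mathrm{SL}_2(R_1)$-translates of $\mathcal T\xi$ is zero. Hence
$$\sqrt{1-\eta^2}\le\|\mathcal T\xi\|\le Cn^{1/5}\eta.$$
It follows that $\|\mathcal T^3\|\le1-cn^{-2/5}$, so $\|\mathcal T^\ell\|\le e^{-\sqrt n}$.

The law of $\Phi_\ell$ is obtained by applying $\mathcal T^\ell$ to a point mass in the regular representation. For (b), apply the bound to the orthogonal complement of the $\mathrm{SL}_2(R_1)$-invariant functions. For (a), each nontrivial irreducible representation has no fixed vector under some factor. In both cases, passing from the $\ell^2$ norm to total variation costs a factor of at most $|R|^{3/2}$. ∎

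**Proof of Theorem A in Model II.** Use all test primes and all residues.

The upper left entry of a uniform element of $\mathrm{SL}_2(R_{p,a})$ lies in the maximal ideal with probability $1/(p+1)$. Conditionally on this, it is uniform in that ideal. So Proposition 5.3(a) gives $\mathbb P(D_{p,a})=O(p^{-2})$, and (H1) with
$$\theta_p=\frac{(1-1/p)^2}{p(p+1)}.$$

For (H2), apply Proposition 2.3 to (6), with $\mathcal D=\overline{\mathbb F}_p\setminus\{a\}$. For low $\alpha$, condition (3) follows from Proposition 5.3(b).

For high $\alpha$, put $k=\lfloor d_0/2\rfloor$ and condition on the $V_j$ with $j>k$. Prescribing $(A_1/A_2)(\alpha)$ then prescribes the value at $\alpha$ of $P_{[1,k]}/P_{[1,k-1]}$. Since $\deg\alpha>2k$, that value determines this rational function over $\mathbb F_p$. Its continued fraction in turn determines $V_1,\dots,V_k$ modulo $p$. So the probability is at most $(1-c)^k\le p^{-8}$.

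The same argument applies to $B$ by reflection. Thus (H2) holds, and Proposition 3.1 applies. ∎

## 6. Model III: independent entries

Let $N(x)$ consist of the first $n-1$ rows of $x-M$. Let $Q=(Q_1,\dots,Q_n)$ be the cofactors of the last row of $x-M$, and let $\omega$ be the last row of $M$. Then
$$P=xQ_n-\omega\cdot Q,\qquad xQ_i=\sum_jM_{ij}Q_j\quad(i<n).\tag{7}$$
We will apply Proposition 3.1 conditionally on $N$.

For a test ring $R$ and $g\in R^n$, let $\langle g\rangle$ be the additive group generated by the coordinates of $g$. Put
$$\rho(g)=\max_y\mathbb P(\omega\cdot g=y).$$
Call $g$ *spread* if every nonzero homomorphism $\psi:\langle g\rangle\to\mathbb R/\mathbb Z$ satisfies $\sum_j\|\psi(g_j)\|^2\ge n^{1/10}$. For spread $g$, (1) gives
$$\mathbb P(\omega\cdot g=y)=|\langle g\rangle|^{-1}+O(e^{-cn^{1/10}})\qquad(y\in\langle g\rangle).\tag{8}$$

The next counting lemma combines Halász's Fourier method, as used in [NV], with a subgroup stratification in the spirit of [Wo].

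**Lemma 6.1.** *For every test ring $R$,*
$$\sum_{g\in R^n\text{ not spread}}\rho(g)^{n-1}\le e^{-cn}.$$

*Proof.* Recall that $\log|R|\le n^{0.06}$. Put $b=\lceil\sqrt n\rceil$. To each $g$ that is not spread, we assign a set $B\subseteq R$ from a fixed family of $e^{o(n)}$ sets. It will contain all but $O(b\log|R|)$ coordinates of $g$, and satisfy
$$\rho(g)\le(1-c)/|B|.\tag{9}$$
Each $B$ is then assigned to at most $e^{o(n)}|B|^n$ vectors, and the lemma follows.

Start with $\Lambda=\langle g\rangle$. Whenever $\Lambda$ has a proper subgroup $\Lambda'$ with at most $b$ coordinates of $g$ in $\Lambda\setminus\Lambda'$, replace $\Lambda$ by $\Lambda'$. This stops after at most $\log_2|R|$ steps. Put $J=\{j:g_j\in\Lambda\}$. By the stopping rule, any subset of $\Lambda$ containing all but $b$ of the $g_j$, $j\in J$, generates $\Lambda$.

Let $\Gamma$ be the set of homomorphisms $\psi:\Lambda\to\mathbb R/\mathbb Z$ with $\sum_{j\in J}\|\psi(g_j)\|^2<n^{1/10}$. By (1) and Fourier inversion, every value of $\sum_{j\in J}\omega_jg_j$ has probability at most $(1+o(1))|\Gamma|/|\Lambda|$.

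*Case $\Gamma=\{0\}$.* Since $g$ is not spread, $\Lambda\ne\langle g\rangle$. So some coordinate lies outside $\Lambda$, and every value of $\omega\cdot g$ modulo $\Lambda$ has probability at most $1-c$. This residue depends only on the $\omega_j$ with $j\notin J$. Hence (9) holds with $B=\Lambda$.

*Case $|\Gamma|\ge2$.* For $h\in\Lambda$, let $\nu(h)$ be the average of $\|\psi(h)\|^2$ over $\psi\in\Gamma$. The function $\sqrt\nu$ is subadditive. On $B_0=\{\nu\le1/100\}$, the average of $\cos2\pi\psi(h)$ exceeds $0.8$. Parseval's identity therefore gives
$$|B_0|\le\frac{|\Lambda|}{0.64\,|\Gamma|}<|\Lambda|.$$

Put $\eta=n^{-1/5}$. By Hoeffding's inequality and a union bound, there are $\psi_1,\dots,\psi_b\in\Gamma$ such that $\frac1b\sum_i\|\psi_i(h)\|^2$ is within $\eta$ of $\nu(h)$ for every $h\in\Lambda$. Define
$$B=\Big\{h\in\Lambda:\ \frac1b\sum_i\|\psi_i(h)\|^2\le2\eta\Big\}.$$
Since $\sum_{j\in J}\nu(g_j)<n^{1/10}$, this set contains all but $n^{3/10}\le b$ of the $g_j$, $j\in J$. So it generates $\Lambda$. It is symmetric and contains $0$.

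For $s=\lfloor n^{1/10}/20\rfloor$, the $s$-fold sumset $sB$ lies in $B_0\neq\Lambda$. The Cayley graph of $(\Lambda,B)$ thus has a geodesic of length $s$ starting at $0$. The translates of $B$ by every third vertex of this geodesic are disjoint, so $|B_0|\ge s|B|/3$. Hence
$$\rho(g)\le2|\Gamma|/|\Lambda|\le10/(s|B|),$$
which gives (9).

Finally, there are at most $|R|^{\log_2|R|}$ choices of $\Lambda$, and at most $|R|^b$ choices of the $\psi_i$. Both numbers are $e^{o(n)}$. ∎

The rows of $N$ are independent, so $\mathbb P(Ng=0)\le\rho(g)^{n-1}$. By Lemma 6.1 and a union bound, with probability $1-e^{-cn}$,
$$\text{in every test ring, every solution of }Ng=0\text{ is spread.}\tag{10}$$

For a spread solution $g$, the group $\langle g\rangle$ is an ideal. Indeed, $g_1,\dots,g_{n-1}$ already generate it, since otherwise a nonzero character would vanish on all coordinates but one. Moreover $xg_i=\sum_jM_{ij}g_j\in\langle g\rangle$ for $i<n$.

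Put $m=\lfloor n/2\rfloor$, $k=\lceil d_0/4\rceil$, $J_1=\{1,\dots,m\}$ and $J_2=\{m+1,\dots,n\}$. Call a test prime $p$ *good* if:

1. $Q(\alpha)\ne0$ for every $\alpha\in\overline{\mathbb F}_p$;
2. the blocks of $M$ indexed by $J_1\times J_2$ and $(J_2\setminus\{n\})\times J_1$ have rank at least $m-k$ modulo $p$.

Goodness depends only on $N$.

**Lemma 6.2.** *Each test prime is good with probability $1-O(1/p)$.*

*Proof.* Expose the first $m-k$ rows of either block one at a time. By (2), applied modulo the span of the earlier rows, they are dependent with probability $O((1-c)^k)$. This handles condition 2.

Let $\alpha$ be low, and put $q=|\mathbb F_p(\alpha)|$. A nonzero spread solution of $N(\alpha)g=0$ has $\langle g\rangle=\mathbb F_q$. By (8) and Lemma 6.1,
$$\mathbb E\,|\ker N(\alpha)|\le1+q^n\big(q^{-1}+Ce^{-cn^{1/10}}\big)^{n-1}+e^{-cn}\le q+2.$$
The kernel always has at least $q$ elements, and it has at least $q^2$ if $Q(\alpha)=0$. So $\mathbb P(Q(\alpha)=0)\le2/(q^2-q)$. The sum over all low $\alpha$ is $O(1/p)$.

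For high $\alpha$, expose the upper left $j\times j$ corners $M_j$ successively. For each high eigenvalue $\alpha$ of $M_j$ modulo $p$, fix a left and a right eigenvector. The coordinates of either span a nonzero $\mathbb F_p$-space stable under multiplication by $\alpha$, so this space has dimension greater than $d_0$.

By (2), outside an event of probability $2n^2(1-c)^{d_0}=O(1/p)$, the following holds for all $j<n$ and all such $\alpha$. The next column lies outside the column space of $\alpha-M_j$, and the next row lies outside its row space. Passing to $M_{j+1}$ then raises the rank by two.

If instead $\alpha-M_j$ is invertible, then $\alpha-M_{j+1}$ has corank at most one. By induction, every $\alpha-M_j$ with $\alpha$ high has corank at most one. The column condition at $j=n-1$ now gives $\operatorname{rank}N(\alpha)=n-1$, that is, $Q(\alpha)\ne0$. ∎

**Proof of Theorem A in Model III.** By Lemma 6.2 and Markov's inequality, the reciprocals of the bad primes sum to at most $1$, except with probability $O(e^{-n^\delta})$. Fix $N$ satisfying this and (10). Let $\mathcal P$ be the set of good primes, and use all residues.

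In a test ring formed from good primes, $\langle Q\rangle$ is an ideal contained in no maximal ideal. So it is the whole ring, and $P$ is nearly uniform by (7) and (8). This gives (H1). By (4), it also gives the part of (H2) concerning low roots.

For high roots, take
$$A=\Big(xQ_n-\sum_{j\in J_1}\omega_jQ_j,\ 1\Big),\qquad B=\Big(\sum_{j\in J_2}\omega_jQ_j,\ 1\Big).$$
By (2) and Proposition 2.3, it suffices to show that, for high $\alpha$ and $i=1,2$, the $\mathbb F_p$-span $W_i$ of $\{Q_j(\alpha):j\in J_i\}$ has dimension at least $d_0/4$.

Let $W\subseteq\mathbb F_p[x]$ be the span of all the $Q_j$. We have $\deg Q_n=n-1$ and $\deg Q_j\le n-2$ for $j<n$. By (7), if $f\in W$ and $\deg f\le n-2$, then $xf\in W$. Euclidean division now shows that a nonzero element of $W$ of least degree divides every $Q_j$. Since $p$ is good, that element is constant. Thus $W$ consists of all polynomials of degree less than $n$, and
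$$\dim(W_1+W_2)\ge d_0.$$

By (7), $\sum_{j\in J_2}M_{ij}Q_j(\alpha)\in W_1+\alpha W_1$ for every $i\in J_1$. By the rank condition, $W_2$ has dimension at most $k+1$ modulo $W_1+\alpha W_1$. Hence
$$d_0\le2\dim W_1+k+1,$$
so $\dim W_1\ge d_0/4$. The other block gives the same bound for $W_2$.

Thus (H2) holds, and Proposition 3.1 applies. ∎

## 7. Proof of Theorem B

A $2$-transitive group containing a transposition contains every transposition, so it is $S_n$. We prove $2$-transitivity by the root-counting method of [BV].

We may assume $\sigma\ge1/2$. Under (Z), the explicit formula for Dedekind zeta functions [LO] gives, uniformly in the number field $K$,
$$\sum_{\substack{X<N\mathfrak p\le2X\\ \deg\mathfrak p=1}}\log N\mathfrak p=X+O\Big(X^\sigma\log X\,\big(\log|\Delta_K|+[K:\mathbb Q]\log X\big)\Big).\tag{11}$$
Take $X=\exp(n^\delta)$, and let $\mathcal H$ be the largest absolute value of a coefficient of $P$. Let $\Omega$ be the event that:

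* the conclusion of Theorem A holds, so in particular $P$ is separable;
* $\log2\mathcal H\le X^{(1-\sigma)/2}$;
* in Model I, $P$ vanishes at no complex root of unity of order at most $m_0$.

The second condition fails with probability $O(1/n)$ by (T). The third fails with probability $O(m_0^{3/2}n^{-1/2})$, by the argument for (5). Thus $\mathbb P(\Omega)=1-O(n^{-\delta})$.

On $\Omega$, let $\kappa\ge1$ be the number of Galois orbits on ordered pairs $(\lambda,\lambda')$ of distinct roots. Each orbit gives a field $K=\mathbb Q(\lambda,\lambda')$ of degree at most $n^2$, with $\log|\Delta_K|\le n^C\log2\mathcal H$.

Let $r_p$ be the number of distinct roots of $P$ in $\mathbb F_p$. If $p$ divides neither $\operatorname{disc}P$ nor the leading coefficient, then $r_p(r_p-1)$ is the total number of degree-one primes above $p$ in these $\kappa$ fields. The excluded primes satisfy $\sum\log p\le n^C\log2\mathcal H$. So (11) gives, on $\Omega$,
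$$\kappa=\frac1X\sum_{X<p\le2X}r_p(r_p-1)\log p+O(1/n).\tag{12}$$
In Model I we may count only roots in $\mathcal A_p$ without affecting (12). The primes at which this changes $r_p$ divide the nonzero integer $\prod_{m\le m_0}\operatorname{Res}(P,x^m-1)$, whose absolute value has logarithm at most $n^C\log2\mathcal H$.

By Lemma 4.1 and Proposition 5.3(a), two given distinct residues in $\mathcal A_p$ are both roots with probability at most $p^{-2}+\varepsilon$ in Models I and II. The same holds in Model III conditionally on $N$, provided (10) holds and $p$ is good. The remaining $N$ have probability $O(1/p)$, and always $r_p\le n$. In all three models, therefore,
$$\mathbb E\,r_p(r_p-1)\le1+O(1/n).$$

Take expectations in (12), using (11) for $K=\mathbb Q$. This gives $\mathbb E[\kappa\mathbf 1_\Omega]\le1+O(1/n)$. Consequently
$$\mathbb P(\Omega,\ \kappa\ge2)\le\mathbb E[\kappa\mathbf 1_\Omega]-\mathbb P(\Omega)=O(n^{-\delta}).$$
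On $\Omega\cap\{\kappa=1\}$ the Galois group is $2$-transitive and contains a transposition, so it is $S_n$. ∎
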